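# Rado's criterion and Roth's theorem for four squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $a_1x_1^2+a_2x_2^2+a_3x_3^2+a_4x_4^2=0$ is partition regular if and only if some non-empty set of its coefficients has sum zero. In particular, every finite colouring of $\mathbb N$ contains a monochromatic Pythagorean quadruple $x^2+y^2+z^2=w^2$. If all four coefficients sum to zero, every set of positive upper density contains a solution in distinct integers. Both theorems were previously known for five or more variables.

## 1. Introduction

An equation is *partition regular* if every finite colouring of $\mathbb N$ admits a monochromatic solution. Rado proved that a linear equation $\sum a_ix_i=0$ with non-zero integer coefficients is partition regular exactly when some non-empty set of coefficients has sum zero. This is *Rado's condition*. Luperi Baglini [16, Question 2] asked for a characterization of this kind for homogeneous polynomials. For the basic nonlinear family $a_1x_1^2+\dots+a_sx_s^2=0$, the best previous results are as follows.

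- **$s\ge5$.** Chow, Lindqvist and Prendiville [2] proved that Rado's condition characterizes partition regularity. Browning and Prendiville [1] proved a density theorem when $\sum a_i=0$.
- **$s=4$.** Lefmann's criterion [13] handles special equations with suitable linear families of solutions, such as $x^2+9y^2=2z^2+8w^2$. The partition regularity of $x^2+y^2+z^2=w^2$ is recorded as open in [3]. Leng, McNamara and Mountakis [15] recently treated the related equation $x^2+y^2w^2=z^2$.
- **$s=3$.** The Erdős–Graham problem on $x^2+y^2=z^2$ is solved for two colours [10, 14], and when only two of the variables must share a colour [5].

We settle the case of four variables. Throughout, $a_1,\dots,a_4$ are non-zero integers, $[N]=\{1,\dots,N\}$, and we consider
$$a_1x_1^2+a_2x_2^2+a_3x_3^2+a_4x_4^2=0. \tag{1}$$

**Theorem 1.** *Equation (1) is partition regular if and only if it satisfies Rado's condition. In that case every finite colouring of $\mathbb N$ admits a monochromatic solution in pairwise distinct integers.*

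**Theorem 2.** *If $a_1+a_2+a_3+a_4=0$, then a subset of $[N]$ containing no solution of (1) in pairwise distinct integers has size $o(N)$.*

Theorem 2 applies, for example, to $x^2+y^2+z^2=3w^2$. Its hypothesis is necessary, as the class $1 \bmod q$ shows for large $q$. Theorem 1 and [2] leave $s=3$ as the only open case of the diagonal quadratic problem. We do not resolve that case.

Call $B\subseteq[N]$ *$M$-syndetic* if it meets $\{q,2q,\dots,Mq\}$ for every positive integer $q\le N/M$. Both theorems follow from the next one.

**Theorem 3.** *Let $I\ne\emptyset$ satisfy $\sum_{i\in I}a_i=0$. Let $\delta>0$ and $M\in\mathbb N$, and let $N$ be sufficiently large. If $A\subseteq[N]$ has $|A|\ge\delta N$ and $B\subseteq[N]$ is $M$-syndetic, then (1) has a solution in pairwise distinct integers with $x_i\in A$ for $i\in I$ and $x_j\in B$ for $j\notin I$.*

*Deduction of Theorems 1 and 2.* Theorem 2 is the case $I=\{1,2,3,4\}$. Necessity in Theorem 1 follows from Rado's theorem, on giving $x$ the colour of $x^2$.

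For sufficiency we use the induction of [2] to find $N_r$ such that every $r$-colouring of $[N_r]$ has a solution of the required kind. Put $M=N_{r-1}$, or $M=1$ if $r=1$. Let $N$ be large and let $A=B$ be the largest colour class in $[N]$. If it is $M$-syndetic, apply Theorem 3. Otherwise some $\{q,\dots,Mq\}\subseteq[N]$ carries at most $r-1$ colours, and we conclude by homogeneity. ∎

**Method.** We write (1) as an equality of norms in two quadratic algebras. Each pair of variables can then be rotated independently of the other pair. Averaging over rotations and applying Cauchy–Schwarz produces four linear forms in two variables. Section 3 shows that such averages detect only genuine quadratic phases. The pairs that extend to solutions form a sparse set, so Section 4 constructs solutions for which both pairs are dominated by pseudorandom weights. Section 5 then expresses a count of solutions as an integral of local densities, and Section 6 shows that these densities cannot all vanish.

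Passing from a norm form to linear forms is an idea of Frantzikinakis and Host [4], building on Kátai; see also Green and Sawhney [7]. The transference step follows Green and Tao [9]. Studying the frequencies of derivatives goes back to Gowers [6].

## 2. Set-up

### 2.1 Conventions

Suppose that Theorem 3 is false. An ultraproduct of counterexamples gives an infinite $N\in{}^*\mathbb N$ and internal sets $A,B\subseteq[N]$ which satisfy the hypotheses but contain no solution of the required kind. Fix them. Put $f_i=1_A$ for $i\in I$ and $f_i=1_B$ otherwise.

Implied constants are standard, and $o(1)$ denotes an infinitesimal. The parameters $d,n,w,Y,\varepsilon,\eta$ below are standard. We identify bounded averages with their standard parts and omit stars on rings. The set $[N]$ carries its Loeb probability measure, with $L^2$ norm $\|\cdot\|_2$. A bounded Loeb measurable function agrees almost everywhere with the standard part of an internal function having the same bounds. Functions on $[N]$ are extended by zero, and $e(t)=e^{2\pi it}$.

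A *long progression* is an arithmetic progression with standard step and length $\asymp N$. A *grid* is a product of two long progressions with the same step, with coordinates $O(N)$. For $j=1,2$ define the $\mathbb Q$-vector space of major arcs
$$\mathfrak M_j=\{\alpha\in{}^*\mathbb R:\ \|q\alpha\|_{\mathbb R/\mathbb Z}\ll N^{-j}\text{ for some standard }q\ge1\}.$$
Choose $\mathbb Q$-linear complements, so that ${}^*\mathbb R=\mathfrak M_j\oplus V_j$.

### 2.2 Quoted results

**(W) Weyl's inequality** [18, §1.1]. Let $P$ be a polynomial of degree at most $2$ such that $e(P)$ has non-infinitesimal average on a long progression or a grid. Then its quadratic coefficients lie in $\mathfrak M_2$. If they vanish, its linear coefficients lie in $\mathfrak M_1$.

**(N) Generalized von Neumann theorem** [9, §4 and Proposition 7.1]. Let $\ell_1,\dots,\ell_4$ be pairwise independent standard integer linear forms mapping a grid into $[N]$. If $g_1,\dots,g_4$ are bounded internal functions and one has infinitesimal $U^3[N]$ norm, then $\prod g_j\circ\ell_j$ has average $o(1)$ on the grid.

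**(I) The $U^3$ inverse theorem** [8], [9, Proposition 8.4]. A bounded internal function with non-infinitesimal $U^3[N]$ norm has non-infinitesimal correlation with a *nilsequence* $\Psi(g^y\Gamma)$. Here $G/\Gamma$ is a standard nilmanifold of step at most $2$, with $G$ connected and simply connected, $\Psi$ is standard and continuous, and $g\in{}^*G$.

**(F) Freiman's lemma** [19, Lemma 5.13]. A finite non-collinear set $S\subseteq\mathbb R^2$ satisfies $|S+S|\ge3|S|-3$.

**(M) Mitsui's prime number theorem** [17]; see [12, §1.2]. Fix a number field $F$ of degree $k$ and an invertible class modulo a non-zero ideal $\mathfrak q$. As $T\to\infty$, the number of prime elements in this class and in $TC$ is
$$\frac{c_F}{\varphi(\mathfrak q)}\,(\operatorname{vol}C+o(1))\frac{T^k}{\log T},\qquad c_F>0,$$
uniformly for convex $C$ in a fixed compact subset of $(F\otimes\mathbb R)^\times$.

Each ideal has $O(1)$ generators in such a region $TC$. So (M) remains true if we count only elements whose norm is $\pm$ a rational prime. We call these simply *primes* of $F$.

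**(S) The fundamental lemma of the sieve** [11, Lemma 6.3]. Let $\mathcal L$ be a set of primes in $(64,z]$, and let $g$ be multiplicative with $0\le g(p)\le32/p$. Suppose that, in a finite family of integers, the proportion divisible by $q$ is $g(q)+r_q$ for each squarefree $q$ composed of primes of $\mathcal L$. For $u\ge1$, the proportion with no prime factor in $\mathcal L$ is
$$(1+O(e^{-u}))\prod_{p\in\mathcal L}(1-g(p))+O\Big(\sum_{q\le z^u}|r_q|\Big).$$

### 2.3 The quadratic factor

Let $\mathbb X$ be the ring $\mathbb R\times\widehat{\mathbb Z}$, with Lebesgue times Haar measure. For $y\in[N]$, let $\xi(y)\in\mathbb X$ consist of the standard part of $y/N$ and the residues of $y$ to all standard moduli.

Let $\mathcal Q$ be the $\sigma$-algebra on $[N]$ generated by the standard parts of all phases $e(\alpha y^2+\beta y)$. The phases with $\alpha\in\mathfrak M_2$ and $\beta\in\mathfrak M_1$ generate the same $\sigma$-algebra as $\xi$. Hence there are countable subspaces $V\subseteq V_2$ and $V'\subseteq V_1$, and Borel functions $0\le G_i\le1$, such that
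$$\mathbb E(f_i\mid\mathcal Q)(y)=G_i(\xi(y),z(y),z'(y)).$$
Here $z(y)\in Z:=\widehat V$ is the character $\alpha\mapsto\operatorname{st}e(\alpha y^2)$, and $z'(y)\in Z':=\widehat{V'}$ is $\beta\mapsto\operatorname{st}e(\beta y)$.

By (W), $(\xi,z,z')$ is uniformly distributed on $[0,1]\times\widehat{\mathbb Z}\times Z\times Z'$. The group $Z$, written additively, is compact and metrizable. Multiplication by any non-zero integer is an automorphism of $Z$.

Put $F_i(\xi,z)=\int G_i(\xi,z,z')\,dz'$, extended by zero to $\mathbb X\times Z$. This is the conditional expectation of $f_i$ given $(\xi,z)$. Define the *local density*
$$\Lambda(\xi_1,\dots,\xi_4)=\int_{a_1z_1+\dots+a_4z_4=0}\ \prod_{i=1}^4F_i(\xi_i,z_i),$$
using Haar probability measure on the indicated subgroup of $Z^4$. Each $z_i$ is uniformly distributed. So $\Lambda$ is $1$-Lipschitz in each $F_i(\xi_i,\cdot)\in L^1(Z)$.

### 2.4 The norm equation

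The coefficients indexed by $I$ include both signs. After permuting the variables and possibly negating (1), we may therefore assume that $a_1,a_2>0$ and $1\in I$. Let $\iota\in\{0,1\}^4$ be the indicator of $I$, and put
$$n_0=a_1\iota_1+a_2\iota_2=-(a_3\iota_3+a_4\iota_4)>0.$$

Let $O=\mathbb Z\oplus\mathbb Z\kappa$ and $O'=\mathbb Z\oplus\mathbb Z\kappa'$ be the rings with $\kappa^2=-a_1a_2$ and $\kappa'^2=-a_3a_4$. We identify them with $\mathbb Z^2$ by these bases. Then $K=O\otimes\mathbb Q$ is an imaginary quadratic field, while $K'=O'\otimes\mathbb Q$ is a quadratic field or $\mathbb Q\times\mathbb Q$. Write $\operatorname{Nm}$ and $\operatorname{Tr}$ for their norms and traces. Define linear forms
$$x_1(b+c\kappa)=\iota_1b-a_2\iota_2c,\qquad x_2(b+c\kappa)=\iota_2b+a_1\iota_1c,$$
and define $x_3,x_4$ on $K'$ in the same way. Then
$$a_1x_1(v)^2+a_2x_2(v)^2=n_0\operatorname{Nm}v,\qquad a_3x_3(v')^2+a_4x_4(v')^2=-n_0\operatorname{Nm}v'. \tag{2}$$
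Thus $x(v,v')=(x_1(v),x_2(v),x_3(v'),x_4(v'))$ solves (1) exactly when $\operatorname{Nm}v=\operatorname{Nm}v'$. We have $x(1,1)=\iota$. Each pair of forms has determinant $\pm n_0$, and each $\ker x_i$ is spanned by an integral element of norm $\pm a_jn_0$ for some $j$.

Let $L=K\otimes K'$, with maximal order $O_L$ and relative norms $\mathcal N:L\to K$ and $\mathcal N':L\to K'$. For every $\gamma\in L$, the point $x(\gamma):=x(\mathcal N\gamma,\mathcal N'\gamma)$ solves (1). Conversely, if $\operatorname{Nm}v=\operatorname{Nm}v'$ and $c=\operatorname{Tr}v+\operatorname{Tr}v'$, then
$$\mathcal N(v+v')=cv,\qquad \mathcal N'(v+v')=cv'. \tag{3}$$
So $x(L_{\mathbb R})$ contains a neighbourhood of $\iota$ in the real cone (1). In particular, none of the polynomials $x_i(\gamma)$ or $x_i(\gamma)-x_j(\gamma)$, $i\ne j$, is constant.

Either $L$ is a field, or $L\cong K\times K$ with $\mathcal N(\gamma_1,\gamma_2)=\gamma_1\gamma_2$. In the second case,
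$$\mathcal N'(\gamma_1,\gamma_2)=\begin{cases}\gamma_1\bar\gamma_2&\text{if }K'\cong K,\\ (\operatorname{Nm}\gamma_1,\operatorname{Nm}\gamma_2)&\text{if }K'\cong\mathbb Q\times\mathbb Q.\end{cases}$$

Fix a positive multiple $Q$ of $30n_0a_1a_2a_3a_4$ with $QO_L\subseteq O\otimes O'$. Put
$$\mathbb U=\{\gamma\in(O_L\otimes\widehat{\mathbb Z})^\times:\ \gamma\equiv1 \bmod Q\}.$$
For $\gamma\in L_{\mathbb R}^\times\times\mathbb U$ we have $x(\gamma)\in\mathbb X^4$. Sections 3–5 derive the following from the absence of solutions.

**Proposition 4.** *For every $d\in\mathbb N$, we have $\Lambda(d\,x(\gamma))=0$ for almost every $\gamma\in L_{\mathbb R}^\times\times\mathbb U$.*

We fix $d$ until the end of Section 5.

## 3. Rotations detect only quadratic phases

A *nilcharacter* is a nilsequence $\Psi(g^y\Gamma)$ with $|\Psi|\le1$ and $\Psi(c\,\cdot)=\chi(c)\Psi(\cdot)$ for all $c\in[G,G]$, where $\chi$ is a character of $[G,G]$. Braces denote coordinatewise fractional parts.

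**Lemma 5.** *Let $\eta>0$.*

*(a) Every $1$-bounded internal function on $[N]$ is a sum of three bounded functions: a $1$-bounded finite linear combination of nilcharacters, a function of $L^2$ norm at most $\eta$, and a function of infinitesimal $U^3$ norm.*

*(b) For each nilcharacter $\psi$ there are vectors $\lambda,\mathbf a\in{}^*\mathbb R^k$, with $k$ standard, and a finite set $E\subset{}^*\mathbb R$ such that for all $y,h\in{}^*\mathbb Z$,*
$$\Big|\psi(y+h)\overline{\psi(y)}-\sum_{\beta\in E}c(h,\beta)\,e\big((\lambda\cdot\{h\mathbf a\}+\beta)y\big)\Big|\le\eta,\qquad |c(h,\beta)|\le1.$$

*Proof.* (a) Project onto the $\sigma$-algebra generated by all nilsequences. By (I), the remainder has infinitesimal $U^3$ norm. A continuous function of finitely many nilsequences is a nilsequence, so the projection is an $L^2$ limit of $1$-bounded nilsequences. Now apply Fejér summation along the torus $[G,G]/(\Gamma\cap[G,G])$.

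(b) Identify $G/[G,G]$ with $\mathbb R^k$ so that $\Gamma$ maps onto $\mathbb Z^k$. Let $\mathbf a$ be the image of $g$. Write $g^h\Gamma=u_h\Gamma$, where $u_h$ lies in a fixed compact set and has image $\{h\mathbf a\}$. Commutators are central and bilinear, so
$$\psi(y+h)=\Psi([g,u_h]^yu_hg^y\Gamma)=e(y\,\lambda\cdot\{h\mathbf a\})\,\Psi(u_hg^y\Gamma)$$
for some $\lambda$ independent of $h$. The functions $\Psi(u\,\cdot)\overline{\Psi(\cdot)}$ descend to $\mathbb R^k/\mathbb Z^k$, and they are equicontinuous for $u$ in a compact set. Approximate them by Fejér means of one fixed order. ∎

The rest of this section holds equally with $x_1,x_2$ interchanged, and with $(O',x_3,x_4)$ in place of $(O,x_1,x_2)$.

For standard $s,t\in O$ with the same non-zero norm, put $\theta=t/s$ and
$$\ell_1(v)=dx_1(sv),\quad \ell_2(v)=dx_2(sv),\quad \ell_3(v)=dx_1(tv),\quad \ell_4(v)=dx_2(tv). \tag{4}$$
Write $\ell_j=b_j\ell_1+c_j\ell_2$ with $b_j,c_j\in\mathbb Q$. Let $v_0\in K$ be the invertible element with $(x_1,x_2)(v_0)=(0,1)$. Evaluating at $v_0/(ds)$ gives
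$$c_2=1,\qquad (c_3,c_4)=(x_1,x_2)(\theta v_0),\qquad a_1c_3^2+a_2c_4^2=a_2.$$
So $\theta\mapsto(c_3,c_4)$ is an injection into a smooth conic. Consequently:

$(\ast)$ *Any given non-trivial rational linear relation among $c_2,c_3,c_4$ holds for at most two values of $\theta$.*

In particular $c_3c_4\ne0$, and by symmetry $b_3b_4\neq0$, for all but finitely many $\theta$. The forms (4) are then pairwise independent.

**Lemma 6.** *Let $g$ be a $1$-bounded internal function with $\mathbb E(g\mid\mathcal Q)=0$. Let $\psi_2,\psi_3,\psi_4$ be nilcharacters and let $\eta>0$. There is a finite set $\mathcal E\subset K$ such that*
$$\Big|\mathbb E_{v\in\mathcal G}\ g(\ell_1v)\prod_{j=2}^4\psi_j(\ell_jv)\Big|\le\eta$$
*whenever $t/s\notin\mathcal E$ and $\mathcal G$ is a grid which the forms (4) map into $[N]$.*

*Proof.* Suppose the average exceeds $\eta$. Choose a coordinate step $\mathbf e$ of $\mathcal G$ with $k:=\ell_1(\mathbf e)\ne0$. Let $M_0$ be the length of the rows of $\mathcal G$ in that direction. Let $\Phi$ be the product being averaged, extended by zero outside $\mathcal G$. Cauchy–Schwarz over the rows gives
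$$\eta^2\le M_0^{-1}\sum_{|h|<M_0}\big|\mathbb E_{v\in\mathcal G}\,\Phi(v+h\mathbf e)\overline{\Phi(v)}\big|.$$
Apply Lemma 5(b) to each $\psi_j$ and use the pigeonhole principle. We obtain $\eta_1>0$, depending only on $\eta$ and the $\psi_j$, an internal set $H\subseteq(-M_0,M_0)$ with $|H|\ge\eta_1M_0$, and constants $\beta_j$, such that for $h\in H$,
$$\Big|\mathbb E_{v\in\mathcal G}\,1_{\mathcal G}(v+h\mathbf e)\,g(\ell_1v+hk)\overline{g(\ell_1v)}\ e\Big(\sum_{j=2}^4\phi_j(h)\ell_j(v)\Big)\Big|\ge\eta_1. \tag{5}$$
Here $\phi_j(h)=\lambda_j\cdot\{h\,\ell_j(\mathbf e)\mathbf a_j\}+\beta_j$, and $\lambda_j$ depends only on $\psi_j$.

On each of the $O(N)$ lines on which $\ell_1$ is constant, the sum in (5) is a geometric series. Hence
$$c_2\phi_2(h)+c_3\phi_3(h)+c_4\phi_4(h)\in\mathfrak M_1\qquad(h\in H). \tag{6}$$

*We claim that, outside finitely many $\theta$, each $\phi_j$ is affine on $H$ modulo $\mathfrak M_1$.* Write $\lambda_j=\lambda_j'+\lambda_j''$, with coordinates in $V_1$ and $\mathfrak M_1$ respectively. Put $\phi_j'(h)=\lambda_j'\cdot\{h\,\ell_j(\mathbf e)\mathbf a_j\}$. Fix $m=2^l$ with $(3/2)^l\eta_1>2$.

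Consider a relation $h_1+\dots+h_m=h_1'+\dots+h_m'$ in $H$. The corresponding signed sum of the vectors $\{h\,\ell_j(\mathbf e)\mathbf a_j\}$ is an integer vector $\mathbf n_j$ with $|\mathbf n_j|_\infty\le m$. By (6),
$$\sum_{j=2}^4c_j\,(\lambda_j'\cdot\mathbf n_j)\in V_1\cap\mathfrak M_1=\{0\}.$$
The triple $(\lambda_j'\cdot\mathbf n_j)_j$ lies in a finite subset of $V_1^3$ that is independent of $s,t,\mathcal G$. Applying a $\mathbb Q$-linear functional to a non-zero triple gives a non-trivial rational relation among the $c_j$. By $(\ast)$, these relations define a finite set $\mathcal E$ of values of $\theta$. If $\theta\notin\mathcal E$, the triple is always zero, so each $\phi_j'$ respects every such relation in $H$.

The $m$-fold sumset of the graph of $\phi_j'|_H$ then has at most $2mM_0$ elements. If the graph were not collinear, $l$ applications of (F) would give it at least $3^l(|H|-3/2)$ elements, contrary to the choice of $l$. So $\phi_j'$ is affine on $H$.

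Also $\lambda_j''=\mathbf r_j+O(1/N)$, where $q\mathbf r_j$ has integer coordinates for some standard $q$. Therefore
$$\lambda_j''\cdot\{h\,\ell_j(\mathbf e)\mathbf a_j\}\equiv h\,\ell_j(\mathbf e)\,\mathbf r_j\cdot\mathbf a_j\pmod{\mathfrak M_1}.$$
This proves the claim.

By the claim and (6), there are $\alpha,\beta$ such that, for $h\in H$, the linear form $\sum\phi_j(h)\ell_j-(\alpha h+\beta)\ell_1$ has coefficients in $\mathfrak M_1$. For any $\varepsilon>0$, the set $\mathfrak M_1$ modulo $1$ is covered by countably many intervals of length $\varepsilon/N$. By countable additivity of Loeb measure, there is a single linear form $\ell_0$ such that, for $\gg N$ values of $h$, (5) holds with phase $e(\alpha h\ell_1v+\ell_0v)$ and bound $\eta_1/2$.

Put $g_1(v)=1_{\mathcal G}(v)\,g(\ell_1v)\,e(\alpha(\ell_1v)^2/2k)$. For suitable unimodular $c(h)$ we obtain
$$\Big|\sum_{|h|<M_0}\sum_vc(h)\,g_1(v+h\mathbf e)\overline{g_1(v)}\,e(\ell_0v)\Big|\gg N^3.$$
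Some row contributes $\gg N^2$. By Parseval's identity and Cauchy–Schwarz, the restriction of $g_1$ to this row has a Fourier sum of size $\gg N$. Thus $g$ correlates with a quadratic phase on a long progression. Such a progression is $\mathcal Q$-measurable up to a null set, contradicting $\mathbb E(g\mid\mathcal Q)=0$. ∎

## 4. Solutions dominated by pseudorandom weights

Let $D\subset L_{\mathbb R}^\times$ be a closed ball, or a product of two closed discs if $L=K\times K$. Assume that $\mathcal N(D)$ and $\mathcal N'(D)$ lie in compact coordinate rectangles $R\subset K_{\mathbb R}$ and $R'\subset K'_{\mathbb R}$ on which the forms $dx_i$ take values in $(0,1)$.

Countably many such $D$ cover $\{\gamma\in L_{\mathbb R}^\times:dx(\gamma)\in(0,1)^4\}$. For almost every other real component, $\Lambda$ vanishes trivially. It therefore suffices to prove Proposition 4 on $D\times\mathbb U$. Constants may now depend on $d,D,R,R'$.

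Given $Y\ge1$, put $X=N/Y$ and
$$\Omega_w=\{v\in O\cap XR:\ p\nmid\operatorname{Nm}v\text{ for all primes }p\le w\}.$$
This is a finite disjoint union of grids of step $W=\prod_{p\le w}p$.

A *test function* is a non-negative function $H$ on $O$ which is a finite average of products $\prod_{j=1}^4g_j(\ell_jv)$. Here the $g_j$ are internal and $1$-bounded, and each $\ell_j$ is a standard integer linear form whose kernel is spanned by an element of non-zero norm. The forms need not be independent. Put
$$\langle H\rangle=\limsup_{w\to\infty}\mathbb E_{v\in\Omega_w}H(v).$$
We make the same definitions on $O'$, using $R'$.

**Proposition 7.** *There is a non-decreasing function $\Theta$, with $\Theta(t)\to0$ as $t\to0$, such that the following holds. For every $Y$ there is an internal random element $\gamma\in O_L\cap\sqrt X\,D$, with $\gamma\equiv1\bmod Q$, satisfying:*

1. *The pair $\tilde\gamma$ consisting of $\operatorname{st}(\gamma/\sqrt X)$ and the standard residues of $\gamma$ is uniformly distributed on $D\times\mathbb U$.*
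2. *With $\pi=\mathcal N\gamma$, every test function on $O$ satisfies $\mathbb EH(\pi)\le\Theta(\langle H\rangle)$. The same holds on $O'$ for $\pi'=\mathcal N'\gamma$.*

### 4.1 Construction

Put $r=1$ if the quadratic algebra under consideration is a field, and $r=2$ if it is $\mathbb Q\times\mathbb Q$. We arrange that the law of $\pi$, and likewise of $\pi'$, is a mixture of laws satisfying
$$\mathbb P(\pi=v)\ll\frac{(\log X)^r}{X^2}\,1_{v\text{ rough}}\prod_km_k(v),\qquad m_k(v)=\mathbb E_{\mathfrak p\in\mathcal P_k}\operatorname{Nm}(\mathfrak p)1_{v\in\mathfrak p}. \tag{7}$$
The index $k$ runs over $O(\log\log X)$ disjoint intervals $[P_k,2P_k]$, with
$$P_k\ge e^{\sqrt{\log X}},\qquad \prod_k2P_k\le X^{1/100}.$$
The set $\mathcal P_k$ consists of $\gg P_k/\log P_k$ prime ideals whose norms are primes in the $k$th interval. *Rough* means that $\operatorname{Nm}v$ has no prime factor $p\le\sqrt X$ outside these intervals.

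**Case 1: $L$ is a field.** Choose $\gamma$ uniformly among the primes of $L$ in $\sqrt XD$ that are $1\bmod Q$. By (M), there are $\asymp X^2/\log X$ of them, and assertion 1 holds. Each of $\pi,\pi'$ determines the norm of $\gamma$, and hence determines $\gamma$ up to $O(1)$ choices. So (7) holds with no intervals.

**Case 2: $L=K\times K$.** A product of two primes of equal size is too sparse for (7), by a factor of $\log X$. We recover this factor by distributing small primes between the two components.

Choose $J$ with $2^J\le10^{-4}\log X<2^{J+1}$. For $1\le j\le J$ put
$$\log P_j=\sqrt{\log X}+4\cdot2^j,\qquad \log P_{J+j}=\log P_j+3\cdot2^{j-1}-1.$$
These $2J$ intervals have the properties stated above. Choose independent uniform primes $\rho_k\equiv1\bmod Q$ of $K$, with norms in $[P_k,2P_k]$. Distinct choices generate distinct ideals.

For each $j\le J$, toss a fair coin to assign one of $\rho_j,\rho_{J+j}$ to a product $\sigma_1$ and the other to a product $\sigma_2$. The numbers $t_j=\log(\operatorname{Nm}\rho_{J+j}/\operatorname{Nm}\rho_j)$ lie in $[3\cdot2^{j-1}-2,\ 3\cdot2^{j-1}]$. Hence $t_j\ge1+\sum_{i<j}t_i$. So, given the $\rho_k$, the $2^J$ possible values of $\log\operatorname{Nm}\sigma_1$ are $1$-separated.

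Write $D=D_1\times D_2$. Choose $\varpi_1,\varpi_2$ independently and uniformly among the primes of $K$ with $\varpi_i\equiv1\bmod Q$ and $\sigma_i\varpi_i\in\sqrt XD_i$. Put $\gamma=(\sigma_1\varpi_1,\sigma_2\varpi_2)$. By (M), there are $\asymp X/(\operatorname{Nm}\sigma_i\,\log X)$ choices for $\varpi_i$, and assertion 1 holds even conditionally on $\sigma_1,\sigma_2$.

Now condition on the $\rho_k$. The product $\sigma=\sigma_1\sigma_2$ does not depend on the coins, and $\pi=\sigma\varpi_1\varpi_2$ is rough. A value of $\pi$ allows $O(1)$ pairs $(\varpi_1,\varpi_2)$. Each pair forces $\operatorname{Nm}\sigma_1\asymp X/\operatorname{Nm}\varpi_1$, and so allows $O(1)$ outcomes of the coins. Therefore
$$\mathbb P(\pi=v\mid(\rho_k))\ll2^{-J}\frac{(\log X)^2}{X^2}\operatorname{Nm}(\sigma)\,1_{\sigma\mid v}\,1_{v\text{ rough}}.$$
Since $2^J\asymp\log X$, averaging over the $\rho_k$ gives (7) for $\pi$.

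If $K'\cong K$, then $\pi'=\gamma_1\bar\gamma_2$ has the law of $\pi$ with $D_2$ replaced by $\bar D_2$, because the law of each $\rho_k$ is invariant under conjugation.

If $K'\cong\mathbb Q\times\mathbb Q$, condition on the coins. Given also the $\rho_k$, the value $\pi'=(\operatorname{Nm}\gamma_1,\operatorname{Nm}\gamma_2)$ determines $(\varpi_1,\varpi_2)$ up to $O(1)$ choices. Averaging over the $\rho_k$ gives (7) with $r=2$. The ideals in $\mathcal P_k$ now express divisibility of the chosen component by $\operatorname{Nm}\rho_k$.

### 4.2 Transference

We deduce assertion 2 from (7). The argument is the same on $O$ and $O'$.

Let $\delta_p\le2/p$ be the proportion of non-units in $O/pO$. By Mertens' theorem for primes in progressions, $\prod_{p\le z}(1-\delta_p)\asymp(\log z)^{-r}$. The primes in the intervals have $\sum1/p=o(1)$.

For small $\varepsilon>0$, let $\mathcal L$ be the set of primes in $(w,X^\varepsilon]$ outside the intervals, and put
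$$\nu(v)=\prod_{p\in\mathcal L}\frac{1_{p\nmid\operatorname{Nm}v}}{1-\delta_p}\ \prod_km_k(v).$$
Then $\nu\ll X^{1/50}$. For $H\ge0$, (7) gives, uniformly in $w$ and $Y$,
$$\mathbb EH(\pi)\ll\varepsilon^{-2}\,\mathbb E_{v\in\Omega_w}\nu(v)H(v). \tag{8}$$

Let $\Phi=\prod g_j\circ\ell_j$ be one of the products occurring in $H$, and let $u_j\in O$ span $\ker\ell_j$. Take $w>64$ larger than every prime factor of $Q\prod\operatorname{Nm}u_j$. Let $\mathcal G$ be one of the grids of $\Omega_w$.

Shifting $v$ by $W\sum h_ju_j$, with $1\le h_j\le\sqrt X$, changes $\mathbb E_{\mathcal G}(\nu-1)\Phi$ by $o(1)$. After the shift, the $j$th factor of $\Phi$ does not depend on $h_j$. Four applications of Cauchy–Schwarz therefore give
$$|\mathbb E_{\mathcal G}(\nu-1)\Phi|^{16}\le\mathbb E_{v\in\mathcal G}\,\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^4}(\nu(v_\omega)-1)+o(1), \tag{9}$$
where $v_\omega=v+W\sum_jh_j^{\omega_j}u_j$. We claim that for every $\Xi\subseteq\{0,1\}^4$,
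$$\mathbb E\prod_{\omega\in\Xi}\nu(v_\omega)=1+O\big(e^{-1/(10\varepsilon)}+1/w\big), \tag{10}$$
with an absolute implied constant.

Expand each $m_k(v_\omega)$ as an average over ideals $\mathfrak p_{k,\omega}$. For a fixed choice of ideals, the conditions $v_\omega\in\mathfrak p_{k,\omega}$ restrict the ten integer parameters of $(v,h^0,h^1)$ to certain classes modulo an integer $q_0\le X^{16/100}$. This modulus is coprime to $W$ and to the primes of $\mathcal L$. In each class, the parameters range over a box with all sides at least $X^{1/3}$.

Sieve this box by $\mathcal L$. If $\omega\ne\omega'$, some variable $h_j^{\omega'_j}$ occurs in $v_{\omega'}$ but not in $v_\omega$. In this variable, $\operatorname{Nm}v_{\omega'}$ is quadratic with leading coefficient non-zero modulo each $p\in\mathcal L$. So $p$ divides both norms with probability $O(p^{-2})$. The density of the condition $p\mid\prod_{\omega\in\Xi}\operatorname{Nm}v_\omega$ is thus
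$$g(p)=|\Xi|\delta_p+O(p^{-2}),\qquad g(p)\le32/p.$$
The remainders in (S) are $r_q\ll qX^{-1/3}$. Their sum over $q\le X^{1/10}$ is negligible compared with the main term, which is $\gg(\log X)^{-32}$. Hence, in every class, the normalized sieve factors in (10) have average $1+O(e^{-1/(10\varepsilon)}+1/w)$.

It remains to sum the weights of the classes. Up to a factor $1+o(1)$, this sum is $\prod_k\mathbb E\prod_{\omega\in\Xi}m_k(v_\omega)$, with the parameters now uniform in $\widehat{\mathbb Z}^{10}$.

Fix $k$, and write $P=P_k$ and $b=|\Xi|$. A tuple of $b$ distinct ideals contributes exactly $1$, by the Chinese remainder theorem in $v$. Consider a tuple with exactly $b'<b$ distinct ideals. It imposes at least one non-trivial congruence on $(h^0,h^1)$, and then $b'$ independent congruences on $v$. It therefore contributes $O(P^{b-b'-1})$. Such tuples form a proportion $O((\log P/P)^{b-b'})$ of all tuples. So the $k$th factor is $1+O(P_k^{-1/2})$, and the product over $k$ is $1+o(1)$. This proves (10).

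Expand the product in (9). By (10), the main terms cancel. Substituting into (8) and letting $w\to\infty$ gives
$$\mathbb EH(\pi)\le C\varepsilon^{-2}\big(\langle H\rangle+e^{-1/(160\varepsilon)}\big),$$
with $C$ independent of $H,Y,\varepsilon$. Taking the infimum over small $\varepsilon$ defines a suitable $\Theta$. This proves Proposition 7. ∎

## 5. Counting solutions: proof of Proposition 4

Let $n$ be large. Use (M) to choose standard elements $\tau_{m,j}\in O_L$, for $1\le m,j\le n$, with the following properties.

- Each is a prime of $L$, or a pair of primes of $K$ if $L=K\times K$.
- The rational primes occurring as their norms are distinct and exceed $2n$.
- Each is $1$ modulo $Q\,n!$.
- For some large $T$, all the $\tau_{m,j}/T$ are as close to $1$ in $L_{\mathbb R}$ as we wish.

Let $S_m\subset O$ consist of the products over $j$ in which the $j$th factor is $\mathcal N\tau_{m,j}$ or its conjugate. Define $S_m'\subset O'$ in the same way from $\mathcal N'$. Factorization at the primes not dividing $Q$ shows that $|S_m|=|S_m'|=2^n$. With $Y=T^{2n}$ we may assume:

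(a) All elements of $S_m$ and $S_m'$ have the same norm $q_m$. The $q_m$ are distinct, squarefree and coprime to $Q$, and $\sum_{p\mid q_m}1/p\le1$.

(b) Each such element $s$ satisfies $s\equiv1\bmod n!$ and $|s/Y-1|\le1/n$.

Take $\gamma,\pi,\pi'$ from Proposition 7 for this $Y$. Independently, choose $m\in[n]$ uniformly, and then $s\in S_m$ and $s'\in S_m'$ uniformly and independently. The point
$$y=d\,x(s\pi,s'\pi')$$
solves (1), and lies in $[N]^4$ for large $n$. Write $\mathbb E_n$ for the expectation.

By (b), $\xi(y):=(\xi(y_i))_i$ differs from $d\,x(\tilde\gamma)$ by an amount tending uniformly to zero in $\mathbb X^4$ as $n\to\infty$. So its law converges weakly to the law $\mu$ of $d\,x(\tilde\gamma)$, which does not depend on $n$. By the remark after (3), the closed set where two real coordinates agree is $\mu$-null. Since there are no solutions of the required kind,
$$\lim_{n\to\infty}\mathbb E_n\prod_{i=1}^4f_i(y_i)=0. \tag{11}$$
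We show that this limit equals $\int\Lambda\,d\mu$. Steps 1 and 2 are written for $y_1$; the other coordinates are treated identically.

### Step 1: functions of small $L^2$ norm

Let $s\in S_m$ and $\ell(v)=dx_1(sv)$. We claim that, for bounded internal $g$,
$$\mathbb E_{v\in\Omega_w}|g(\ell v)|\ll\|g\|_2, \tag{12}$$
uniformly in $n,s,w$.

The coefficients of $\ell$ are $dx_1(s)$ and $-da_2x_2(s)$. The larger has size $\asymp Y$. By (2) and (a), their greatest common divisor divides $dQ$.

For $p\nmid dQ$, put $\Delta_p(y)=p\,\mathbb P(\ell(v)\equiv y\bmod p)$, where $v$ is a uniform unit of $O/pO$. This function has mean $1$ and is at most $1+O(1/p)$. If also $p\nmid q_m$, then $\ker\ell$ is spanned modulo $p$ by a unit. Each line $\ell(v)\equiv y$ then contains at most two non-units, so $\Delta_p=1+O(1/p)$ and
$$\|\Delta_p\|_2^2=1+O(p^{-2}). \tag{13}$$
By (a), it follows that $\Delta=\prod_{p\le w,\ p\nmid dQ}\Delta_p$ has $\|\Delta\|_2\ll1$.

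A line $\ell(v)=y$ meets $O\cap XR$ in a progression of $O(X/Y)$ points. Counting these in complete periods modulo $W$ gives
$$\mathbb P_{v\in\Omega_w}(\ell v=y)\ll\frac{X/Y}{X^2}\,\Delta(y)=\frac{\Delta(y)}N.$$
Cauchy–Schwarz now proves (12).

For $|g|\le1$, Proposition 7 and (12) give
$$\mathbb E_n|g(y_i)|\le\Theta(C\|g\|_2). \tag{14}$$
Apply this to continuous functions of $\xi$ and let $n\to\infty$. We get $\mu(\xi_i\in U)\le\Theta(C|U|^{1/2})$ for open $U\subseteq\mathbb X$. So the marginals of $\mu$ are absolutely continuous.

### Step 2: functions orthogonal to quadratic phases

Let $g_1,\dots,g_4$ be internal and $1$-bounded, with $\mathbb E(g_1\mid\mathcal Q)=0$. We claim that
$$\lim_{n\to\infty}\mathbb E_n\prod_ig_i(y_i)=0. \tag{15}$$
Given $m$ and $\gamma$, the elements $s$ and $s'$ are independent. By Cauchy–Schwarz, the squared modulus of the expectation is at most $\mathbb EH(\pi)$, where
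$$H(v)=\mathbb E_m\big|\mathbb E_{s\in S_m}\,g_1(dx_1(sv))\,g_2(dx_2(sv))\big|^2.$$
This is a test function, so it suffices to show that $\langle H\rangle\to0$.

Expanding the square gives an average over $s,t\in S_m$ of
$$g_1(\ell_1v)\,g_2(\ell_2v)\,\overline{g_1(\ell_3v)}\,\overline{g_2(\ell_4v)},$$
with the forms (4). Fix $\eta>0$ and apply Lemma 5(a) to the last three factors in turn.

The parts of small $L^2$ norm contribute $O(\eta)$ by (12). If $t/s$ avoids a finite set independent of $n$ and $w$, then on every grid of $\Omega_w$ the $U^3$-uniform parts contribute $o(1)$ by (N), and the finitely many nilcharacter terms contribute at most $\eta$ in total by Lemma 6. For each $s$, only $O_\eta(1)$ values of $t$ are excluded. Hence $\langle H\rangle\le O(\eta)+O_\eta(2^{-n})$, which proves (15).

### Step 3: quadratic phases

Let $\alpha_i\in V$ and $\beta_i\in V'$, and let $\phi$ be continuous on $\mathbb X^4$. We claim that
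$$\lim_{n\to\infty}\mathbb E_n\,\phi(\xi(y))\prod_ie(\alpha_iy_i^2+\beta_iy_i)=\begin{cases}\int\phi\,d\mu&\text{if all }\beta_i=0\text{ and all }\alpha_i/a_i\text{ are equal},\\0&\text{otherwise.}\end{cases} \tag{16}$$
In the first case the product of phases is $1$, because $y$ solves (1).

In the second case, replace $\phi(\xi(y))$ by $\phi(d\,x(\tilde\gamma))$, which depends only on $\gamma$. Write the total phase as $P(s\pi)+P'(s'\pi')$, where $P$ collects the terms $i=1,2$ and $P'$ the terms $i=3,4$.

Suppose that $P$ is not a scalar multiple of $\operatorname{Nm}$. For distinct $s,t\in S_m$, the element $t/s$ has norm $1$, and differs from $\pm1$ by (b). It acts on $K$ with eigenvalues $\vartheta^{\pm1}$, where $\vartheta\ne\pm1$. So it fixes no non-zero linear form, and the only quadratic forms it fixes are multiples of $\operatorname{Nm}$. Thus $P(sv)-P(tv)$ is a non-zero polynomial, with quadratic coefficients in $V_2$ and linear coefficients in $V_1$. By (W), the test function
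$$H(v)=\mathbb E_m|\mathbb E_{s\in S_m}e(P(sv))|^2$$
has $\langle H\rangle=2^{-n}$. Cauchy–Schwarz and Proposition 7 give the limit $0$. The same argument applies to $P'$.

If both $P$ and $P'$ are multiples of the norm, the total phase is $\alpha q_m\operatorname{Nm}\pi$ for some $\alpha\in V\setminus\{0\}$. By (2), $H(v)=|\mathbb E_me(\alpha q_m\operatorname{Nm}v)|^2$ is a test function. The $q_m$ are distinct, so (W) gives $\langle H\rangle=1/n$. The limit is again $0$.

### Step 4: conclusion

Approximate each $G_i$ within $\eta$ in $L^2$ by a function $\tilde G_i$ with values in $[0,1]$ which is a finite sum of continuous functions of $\xi$ times characters of $Z\times Z'$. Define $\tilde F_i$ and $\tilde\Lambda$ from the $\tilde G_i$ as in §2.3.

By (15) and (14), replacing each $f_i$ by $\tilde G_i(\xi,z,z')$ changes the limit in (11) by $O(\Theta(C\eta))$. The characters of $Z^4$ that are trivial on $\{\sum a_iz_i=0\}$ are exactly the $(a_i\alpha)_i$ with $\alpha\in V$. So by (16) the new limit is $\int\tilde\Lambda\,d\mu$.

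Let $\eta\to0$. Since the marginals of $\mu$ are absolutely continuous, $\int\tilde\Lambda\,d\mu\to\int\Lambda\,d\mu$. Hence $\int\Lambda\,d\mu=0$. As $\Lambda\ge0$, Proposition 4 follows. ∎

## 6. Positivity: proof of Theorem 3

### 6.1 Vanishing on an open group

Let
$$\mathbb G=\{(v,v')\in(O\otimes\mathbb X)^\times\times(O'\otimes\mathbb X)^\times:\ \operatorname{Nm}v=\operatorname{Nm}v'\}=\mathbb G_\infty\times\prod_p\mathbb G_p.$$

**Lemma 8.** *There is a power $Q_1$ of $Q$ with the following property. Let $\mathbb G_1$ be the group of $g\in\mathbb G$ with $g\equiv1\bmod Q_1$ and $g_\infty$ in the identity component. For every $d\in\mathbb N$, we have $\Lambda(d\,x(g))=0$ for almost every $g\in\mathbb G_1$.*

*Proof.* The homomorphism $(\mathcal N,\mathcal N'):L_{\mathbb R}^\times\times\mathbb U\to\mathbb G$ is a product of local homomorphisms. At $\infty$ and at $p\mid Q$, its image contains a neighbourhood of the identity: by (3), take $\gamma=(v+v')/\sqrt c$ with $\sqrt c$ near $2$.

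Let $p\nmid Q$. Both relative norms of $b+b'\kappa\kappa'$ equal $b^2-a_1a_2a_3a_4b'^2$, and this form represents every unit of $\mathbb Z_p$. By (3), the image therefore contains every $(v,v')\in\mathbb G_p$ for which $c$ is a unit. Given $v$, the reduction of $v'$ is uniform on a conic with at least $p-1$ points, of which at most two have a given trace. Since $p\ge7$, the image is a subgroup of measure greater than $1/2$. So it is all of $\mathbb G_p$.

Thus the full image is open and contains $\mathbb G_1$ for a suitable $Q_1$. Under a continuous surjective homomorphism of $\sigma$-compact locally compact groups, a Borel set with null preimage is null. Now apply Proposition 4. ∎

### 6.2 Vanishing along rays

We will use the following continuity principle twice.

$(\ast\ast)$ *Suppose random points $\xi^{(w)}$ of $\mathbb X$ converge in probability to $\xi$, and all these points have densities bounded in $L^2(\mathbb X)$. Then $\mathbb E\|F_i(\xi^{(w)},\cdot)-F_i(\xi,\cdot)\|_{L^1(Z)}\to0$.*

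This is clear for continuous compactly supported $F_i$. The general case follows by approximation in $L^2(\mathbb X\times Z)$ and Cauchy–Schwarz.

Call $u\in\mathbb X^4$ *admissible* if $u=x(g)$ for some $g\in\mathbb G_1$, and each $u_i$ is non-zero at every place and a unit at all but finitely many primes. From now on, $k$ is a uniform random point of $[0,1]\times\widehat{\mathbb Z}$.

**Lemma 9.** *If $u$ is admissible, then $\Lambda(ku)=0$ almost surely.*

*Proof.* Write $u=x(g)$. For large $w$, put $d_w=\prod_{p\le w}p^{\operatorname{ord}_pk}$. Let $k_w\in\mathbb X^\times$ equal $k/d_w$ at $\infty$ and at $p\le w$, and equal $1$ at $p>w$. Independently of $k$, choose $h$ according to Haar measure on
$$\{h\in\mathbb G_1:\ |h_\infty-1|\le1/w,\ h\equiv1\bmod w!\}.$$
Set $\xi^{(w)}=d_w\,x(k_wgh)$. Let $E_w$ be the event $k_w\equiv1\bmod Q_1$. On $E_w$ we have $k_wg\in\mathbb G_1$, so Lemma 8 gives
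$$1_{E_w}\Lambda(\xi^{(w)})=0\quad\text{almost surely}. \tag{17}$$

At $\infty$ and at $p\le w$, we have $\xi_i^{(w)}=k\,x_i(gh)$. Hence $\xi^{(w)}\to ku$. For large $w$, the element $x_i(gh)$ has the same valuation as $u_i$ at every $p\le w$, and at least half its absolute value at $\infty$. So these components of $\xi_i^{(w)}$ have a uniformly bounded joint density.

At $p>w$, the components are $x_i(d_wg_ph_p)$. The elements $d_wg_ph_p$ are Haar distributed in $\mathbb G_p$, independently of each other and of the earlier components. Both norms map the local units onto $\mathbb Z_p^\times$, so $\mathbb G_p$ projects onto each unit group. These components therefore have density $\prod_{p>w}\Delta_p$, with $\Delta_p$ defined as in Step 1 for the form $x_i$. By (13), this product converges and is bounded in $L^2$.

The point $ku_i$ also has bounded density. So $(\ast\ast)$ and (17) give $\mathbb E\,1_{E_w}\Lambda(ku)\to0$.

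Finally, $1_{E_w}$ converges weakly in $L^2$ to $1/\varphi(Q_1)$. To see this, let $\chi$ be a non-principal character modulo $Q_1$. Then $\chi(k_w)$ is a function of $(k_p)_{p\mid Q}$ times
$$\prod_{p\le w,\ p\nmid Q}\bar\chi(p)^{\operatorname{ord}_pk}.$$
These factors are independent, with means $(1-1/p)/(1-\bar\chi(p)/p)$. By Dirichlet's theorem, the product of the means over any tail of the primes tends to $0$. So $\chi(k_w)$ is asymptotically orthogonal to every function of finitely many components of $k$, and tends weakly to $0$. Expanding $1_{E_w}$ in characters gives the stated limit. Hence $\mathbb E\Lambda(ku)=0$. ∎

### 6.3 A ray on which the density is positive

Write $F_A$ and $F_B$ for the functions $F_i$ belonging to $1_A$ and $1_B$, and let $I^c=\{1,2,3,4\}\setminus I$. For $t\in Z$ put
$$C((\xi_i)_{i\in I};t)=\int_{\sum_{i\in I}a_iz_i=t}\ \prod_{i\in I}F_A(\xi_i,z_i),$$
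using the invariant probability measure on the coset. Then
$$\Lambda(\xi)=\int_{Z^{I^c}}C\Big((\xi_i)_{i\in I};-\sum_{j\in I^c}a_jz_j\Big)\prod_{j\in I^c}F_B(\xi_j,z_j)\,dz_j. \tag{18}$$

Since $|I|\ge2$, the function $C(k,\dots,k;t)$ is a convolution of at least two bounded functions, and so is continuous in $t$. Since $\sum_{i\in I}a_i=0$, the subgroup $\{\sum_{i\in I}a_iz_i=0\}$ contains the diagonal. Therefore
$$C(k,\dots,k;0)=\int_{\sum_{i\in I}a_iz_i=0}\ \int_Z\prod_{i\in I}F_A(k,z+z_i)\,dz.$$
The inner integral is continuous and non-negative in $(z_i)$. It is positive at $0$ whenever $F_A(k,\cdot)$ is not null. This happens for a set of $k$ of positive measure, because $\int F_A\ge\delta$.

Hence there are $c>0$, a neighbourhood $U$ of $0$ in $Z$, and a set $E$ of positive measure such that
$$C\Big(k,\dots,k;-\sum_{j\in I^c}a_jz_j\Big)\ge2c\qquad(k\in E,\ z_j\in U). \tag{19}$$
If $I^c$ is empty, this contradicts Lemma 9 for $u=(1,1,1,1)$. Assume now that $|I|\in\{2,3\}$.

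**Using syndeticity.** We have $\sum_{m\le M}1_B(my)\ge1$ for $y\le N/M$. Also $\xi(my)=m\xi(y)$ and $z(my)=m^2z(y)$. The map $(\xi,z)\mapsto(m\xi,m^2z)$ preserves measure onto its image, since it expands $\mathbb R$ by $m$ and contracts $\widehat{\mathbb Z}$ by $m$. Taking conditional expectations therefore gives
$$\sum_{m\le M}F_B(m\xi,m^2z)\ge1$$
for almost every $(\xi,z)$ with $0<\xi_\infty<1/M$. Integrate over $z\in\bigcap_{m\le M}m^{-2}U$. For almost every such $\xi$, we obtain
$$\int_UF_B(m\xi,z)\,dz>0\quad\text{for some }m\le M. \tag{20}$$

**Choosing the rays.** For large $w$, define $\zeta\in\mathbb X$ by $\zeta_\infty=1/w$, by $\zeta_p=w!$ for $p\le w$, and by $\zeta_p=1$ for $p>w$. For each $m\le M$, we construct a solution $u=u^{(m)}\in\mathbb X^4$ of (1) with $u_j=m\zeta$ for all $j\in I^c$.

At $\infty$ and at $p\le w$, take $u_i=1$ for $i\in I\setminus\{1\}$, and
$$u_1=\Big(1-a_1^{-1}m^2\zeta^2\sum_{j\in I^c}a_j\Big)^{1/2}.$$
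For large $w$ this root exists, and may be chosen close to $1$ in $\mathbb R$ and congruent to $1$ modulo $w!$ in $\mathbb Z_p$.

At $p>w$, choose units $u_i$, for $i\in I$, such that
$$\sum_{i\in I}a_iu_i^2=-m^2\sum_{j\in I^c}a_j,\qquad a_1u_1^2+a_2u_2^2\in\mathbb Z_p^\times.$$
Such units exist. Modulo $p$, the equation has at least $p^{|I|-1}-p^{|I|-2}$ solutions. Only $O(p^{|I|-2})$ of them have a zero coordinate or satisfy $a_1u_1^2+a_2u_2^2\equiv0$. For the last assertion when $|I|=2$, note that $2\notin I$ because $a_1,a_2>0$, so $u_2=m$ is fixed. Hensel's lemma lifts any remaining solution.

By (2), and since $x(1,1)=\iota$ and each pair of forms has determinant $\pm n_0$, every $u^{(m)}$ is admissible for large $w$. For $i\in I$, the element $u_i^{(m)}$ lies in $\mathbb R_{>0}\times\widehat{\mathbb Z}^\times$ and tends to $1$ as $w\to\infty$.

By $(\ast\ast)$ and (19), we can therefore fix a large $w>M$ and a set $E'\subseteq E$ of positive measure such that
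$$C\Big((ku_i^{(m)})_{i\in I};-\sum_{j\in I^c}a_jz_j\Big)\ge c\qquad(k\in E',\ z_j\in U,\ m\le M).$$
The law of $\zeta k$ is absolutely continuous, so (20) applies to $\xi=\zeta k$ almost surely. By (18), for almost every $k\in E'$ there is an $m\le M$ with
$$\Lambda(ku^{(m)})\ge c\Big(\int_UF_B(m\zeta k,z)\,dz\Big)^{|I^c|}>0.$$
This contradicts Lemma 9. Theorem 3 follows, and with it Theorems 1 and 2. ∎
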